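\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}
\newcommand{\bu}{\mathbf u}\newcommand{\bp}{\mathbf p}\newcommand{\bq}{\mathbf q}
\newcommand{\ii}{\mathrm i}\newcommand{\ca}{c_{\mathrm{area}}}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Vol}{Vol}\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Area Siegel--Veech constants in arbitrary REL]{Area Siegel--Veech constants for affine invariant submanifolds of arbitrary REL}
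\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the area Siegel--Veech constant, the sum of Lyapunov exponents and the volume of every affine invariant submanifold as intersection numbers. The relative periods enter through a determinant of height pairing classes. It follows that, up to powers of $\pi$, these invariants lie in the affine field of definition. We give examples in genus four where the sum of Lyapunov exponents is $2\pm\sqrt5/30$. They disprove the rationality conjecture of Eskin, Kontsevich and Zorich, and the general $\psi$-class formula conjectured by Chen, M\"oller and Sauvaget. On the other hand, we prove the $\psi$-class formulas for volumes and Siegel--Veech constants for all strata of quadratic differentials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix nonnegative integers $\mu=(m_1,\dots,m_n)$ with sum $2g-2$. The stratum $\Omega\cM_{g,n}(\mu)$ parameterizes Abelian differentials $(X,\omega)$, or flat surfaces, with labeled zeros of these orders. By \cite{EM18,EMM15}, each ${\rm GL}_2^+(\bR)$-orbit closure is locally given by real linear equations in period coordinates. We call its normalization $\cM$ an \emph{affine invariant submanifold}. Three basic invariants of $\cM$ are its volume, its area Siegel--Veech constant $\ca(\cM)$, and the sum $L(\cM)$ of its nonnegative Lyapunov exponents. By \cite[Theorem~1]{EKZ14}, which applies to every $\cM$ by \cite{AMY13},
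\begin{equation}\label{eq:EKZ}
L(\cM)=\frac{\kappa_\mu}{12}+\frac{\pi^2}{3}\ca(\cM),\qquad \kappa_\mu=\sum_{i}\frac{m_i(m_i+2)}{m_i+1}.
\end{equation}
Eskin, Kontsevich and Zorich conjectured in \cite[Section~1]{EKZ14} that $\pi^2\ca(\cM)$ is always rational.

Write $\dim\cM=a+r$, where $a$ counts the absolute periods and $r$, the \emph{REL} of $\cM$, counts the purely relative ones. Let $k\subset\bR$ be the affine field of definition. Let $\bP\ol\cM$ be the normalized closure of $\bP\cM=\cM/\bC^*$ in the multi-scale compactification. It carries the class $\xi=c_1(\cO(1))$, the Hodge class $\lambda$, the cotangent classes $\psi_i$ and the boundary class $\delta$. Chen, M\"oller and Sauvaget conjectured \cite[Conjecture~4.3]{CMS23} that
\begin{equation}\label{eq:conj}
\ca(\cM)\overset{?}{=}-\frac1{4\pi^2}\cdot\frac{\int\xi^{a-2}\psi_1\cdots\psi_r\,\delta}{\int\xi^{a-1}\psi_1\cdots\psi_r}.
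\end{equation}
Formulas of this type are known for Hurwitz spaces of torus covers \cite{CMZ18} and for strata of Abelian differentials \cite{CMSZ20}. Chen, Goujard and M\"oller \cite{CGM25} proved \eqref{eq:conj} for all $\cM$ with $r=0$. The search for a formula valid for every $\cM$ is listed as open in \cite[Section~3]{CM26}.

We give such a formula. A \emph{smooth model} is a resolution $Y\to\bP\ol\cM$ with normal crossing boundary. Choose degree zero divisors $c_1,\dots,c_r$, supported on the zeros, that give coordinates for the relative periods. Their height pairings, taken in the part of the Jacobian seen by the tangent space of $\cM$, define classes $\theta_{ij}\in H^2(Y,k)$ (see Section~\ref{sec:height}). We set
\[
\vartheta=\det(\theta_{ij})_{1\le i,j\le r}\in H^{2r}(Y,k).
\]

\begin{theorem}\label{thm:main}
For every affine invariant submanifold $\cM$ and every smooth model $Y$,
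\begin{equation}\label{eq:main}
\ca(\cM)=-\frac1{4\pi^2}\cdot\frac{\int_Y\xi^{a-2}\vartheta\,\delta}{\int_Y\xi^{a-1}\vartheta},\qquad
L(\cM)=-\frac{\int_Y\xi^{a-2}\vartheta\,\lambda}{\int_Y\xi^{a-1}\vartheta}.
\end{equation}
The denominator is nonzero. In fact, with the normalization of Section~\ref{sec:vol},
\begin{equation}\label{eq:vol}
\Vol(\cM)=\frac{2(2\pi\ii)^a}{(a+r-1)!}\int_Y\xi^{a-1}\vartheta.
\end{equation}
\end{theorem}

For $r=0$ we have $\vartheta=1$, and we recover the main theorem of \cite{CGM25} by a different method.

\begin{cor}\label{cor:field}
The numbers $\pi^2\ca(\cM)$, $L(\cM)$ and $\pi^{-a}\Vol(\cM)$ lie in $k$. In particular, if $k=\bQ$, then the rationality conjecture holds for $\cM$, and the Masur--Veech volume of $\cM$ is a rational multiple of $\pi^a$.
\end{cor}

The statement on volumes was proved for $r=0$ by Koziarz and Nguyen \cite{KN20}. The field $k$ cannot be replaced by $\bQ$.

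\begin{theorem}\label{thm:irr}
There are affine invariant submanifolds $\cM_\pm$ of $\Omega\cM_{4,4}(2,2,1,1)$ with $a=2$ and $r=1$ such that
\[
\pi^2\ca(\cM_\pm)=\frac{47}{12}\pm\frac{\sqrt5}{10},\qquad L(\cM_\pm)=2\pm\frac{\sqrt5}{30}.
\]
Hence the rationality conjecture of \cite{EKZ14} is false. So is \eqref{eq:conj}, even if $\psi_1\cdots\psi_r$ is replaced by an arbitrary rational cohomology class.
\end{theorem}

The $\psi$-classes do give the right answer in the case that motivated \eqref{eq:conj}. Let $\cQ$ be a component of a stratum of quadratic differentials of genus $g$ that have at most simple poles and are not squares. Suppose there are $r$ singularities $z_1,\dots,z_r$ of even order and $s$ of odd order. Put $a=2g-2+s$, let $\zeta=c_1(\cO(1))$ on $\bP\ol\cQ$, and let $\Psi=\psi_1\cdots\psi_r$.

\begin{theorem}\label{thm:quad}
With integrals taken over $\bP\ol\cQ$, the Masur--Veech volume, the area Siegel--Veech constant and the sum $L^+$ of the invariant Lyapunov exponents of $\cQ$ are
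\begin{gather*}
\operatorname{vol}(\cQ)=\frac{2^{r-s+3}(2\pi\ii)^a}{(a+r-1)!}\int\zeta^{a-1}\Psi,\\
\ca(\cQ)=-\frac1{2\pi^2}\cdot\frac{\int\zeta^{a-2}\Psi\,\delta}{\int\zeta^{a-1}\Psi},\qquad
L^+(\cQ)=-2\,\frac{\int\zeta^{a-2}\Psi\,\lambda}{\int\zeta^{a-1}\Psi}.
\end{gather*}
\end{theorem}

These are Conjectures~1.1 and~1.9 of \cite{CMS23}. They were known for $r=0$ \cite{CMS23,CGM25}, and the volume formula is still recorded as conjectural in \cite{MP26}.

The proof of Theorem~\ref{thm:main} starts from Kontsevich's formula \cite{Kon97}, which computes $L(\cM)$ from the volume form $\beta$ transverse to the Teichm\"uller discs. Kontsevich already suggested that $\beta$ represents a rational class. We map $\bP\cM$ locally to a homogeneous space with compact stabilizers. There, Weyl's unitary trick shows that a multiple of $\beta$ differs from $\xi^{a-2}\det(\Theta_{ij})$ by the differential of an invariant form, where the $\Theta_{ij}$ are Betti forms. Invariant forms are small enough at infinity for Stokes' theorem to hold. The forms $\Theta_{ij}$ are singular along the boundary, and their products need not represent the products of the classes $\theta_{ij}$. We show that the discrepancy disappears after taking the determinant and multiplying by $\xi^{a-2}$.

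The classes $\theta_{ij}$ are a version of Lear's extension of the biextension bundle (see \cite{Hai13,HJ15}). The asymptotics that we use for the height pairing are those of \cite{BHJ18}, and the idea of treating such singularities by passing to all toroidal blow-ups is taken from the theory of b-divisors (see \cite{BBHJ22}). For REL one, Nguyen \cite{Ngu25} has computed volumes of Prym eigenform loci by intersection theory, using a different current on the universal curve.

Section~\ref{sec:back} collects background and defines the height classes. Section~\ref{sec:beta} identifies the transverse volume form. Theorem~\ref{thm:main} is proved in Section~\ref{sec:int}. Section~\ref{sec:ex} contains the proofs of Theorems~\ref{thm:quad} and~\ref{thm:irr}. The latter is a direct count of cylinders and does not use Theorem~\ref{thm:main}.

\section{Affine invariant submanifolds and their height classes}\label{sec:back}

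All volumes and intersection numbers are understood in the orbifold sense, and $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$. We write $U=\bP\cM$ and $m=\dim U=a+r-1$. Everything below applies equally to finite unramified covers of $\cM$.

\subsection{Affine invariant submanifolds}

Let $A\subset H^1(X,\bR)$ be the image of the real tangent space of $\cM$. It is a flat symplectic subbundle \cite{AEM17}, so $a=2\rho$ is even, and it is defined over $k$ \cite{Wri14}. By Filip's theorems, $A$ is a sub-variation of Hodge structure \cite{Fil16a} and $\cM$ is quasi-projective \cite{Fil16b}. We denote by $V\subset H_1(X,\bR)$ the Poincar\'e dual of $A$, by $B$ the intersection form on $V$, and by $E=A^{1,0}$ the Hodge bundle of $A$.

Since the zeros are labeled, the space $R$ of purely relative tangent vectors is constant. Fix integral degree zero divisors $c_1,\dots,c_r$ supported on the zeros that restrict to a basis of $R^*$. Locally choose chains $\gamma_i$ with $\partial\gamma_i=c_i$ and a symplectic basis $\alpha_1,\dots,\alpha_\rho,\alpha'_1,\dots,\alpha'_\rho$ of $V$. The periods of this basis together with $b_i=\int_{\gamma_i}\omega$ are local coordinates on $\cM$.

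\subsection{Volume normalization and Lyapunov exponents}\label{sec:vol}

The Lebesgue measure in these coordinates is globally defined on $\cM$. We let $\Vol(\cM)$ be $2(a+r)$ times the measure of $\{\Area\le1\}$. If $k=\bQ$, it differs from the usual lattice normalization by a rational factor.

We also write $\xi=dd^c\log\Area(\omega)$ for the curvature form of $\cO(1)$ on $U$. The measure induced on $U$, of total mass $\Vol(\cM)$, is
\begin{equation}\label{eq:measure}
\frac{2(2\pi\ii)^a}{(a-1)!}\;\xi^{a-1}\wedge\prod_{i=1}^r\frac{\ii\,db_i\wedge d\bar b_i}{2\Area(\omega)}.
\end{equation}
For $r=0$ this is the computation of \cite[Lemma~2.1]{Sau18}. In coordinates that diagonalize the area, our measure is $2^a$ times the standard one, the cones have standard measure $\frac{\pi^a}{a!}|\xi^{a-1}|$, and $\xi$ has $\rho$ negative eigenvalues. The general case follows because the area does not involve the $b_i$. Let $\mathfrak m$ be the probability measure proportional to \eqref{eq:measure}.

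For a flat sub-variation $H\subset H^1(X,\bR)$, let $\lambda_H\geq0$ be the curvature form of the Hodge metric on $\det H^{1,0}$. The Kontsevich--Forni formula \cite{Kon97,For02,FMZ14} says that the sum of the nonnegative Lyapunov exponents of $H$ is
\begin{equation}\label{eq:KF}
L(H)=-\int_U(\lambda_H/\xi)\,d\mathfrak m,
\end{equation}
where $\eta/\xi$ denotes the ratio of the restrictions of two $2$-forms to the Teichm\"uller discs.

\subsection{Smooth models}

A smooth model is a smooth proper Deligne--Mumford stack $Y$ with projective coarse space and a morphism $Y\to\bP\ol\cM$ that is an isomorphism over $U$, such that $D=Y\setminus U$ is a normal crossing divisor. Smooth models exist by resolution of singularities, since the multi-scale compactification \cite{BCGGM} has projective coarse space \cite{CCM24}.

We call a component of $D$ \emph{vertical} if it maps into a boundary divisor of the ambient compactification given by a two-level graph. The class $\delta$ is the pullback of the ambient boundary class. Modulo vertical divisors it agrees with the pullback of the horizontal divisor, and with that of the boundary of $\ol\cM_{g,n}$. Mumford's formula and \cite[Proposition~6.3]{CCM24} give
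\begin{equation}\label{eq:mumford}
12\lambda=\delta-\kappa_\mu\xi\quad\text{modulo vertical divisors.}
\end{equation}
The bundle $E$ extends to $Y$ as a direct summand of the Hodge bundle of the family of stable curves, and $\cO(-1)$ is a subbundle of $E$.

\subsection{Betti forms and height classes}\label{sec:height}

Let $\omega_1,\dots,\omega_\rho$ be the frame of $E$ dual to the $\alpha_s$. Let $\tau$ be its matrix of $\alpha'$-periods and $\bu_i=(\int_{\gamma_i}\omega_s)_s\in\bC^\rho$. Write $\bu_i=\bp_i+\tau\bq_i$ with real vectors $\bp_i,\bq_i$. Then $\nu_i=(\bp_i,\bq_i)$ is the unique element of $V$ with the same periods as $\gamma_i$ on $E$. Changing $\gamma_i$ translates $\nu_i$ by a $k$-rational vector. Hence the \emph{Betti forms}
\[
\Theta_{ij}=B(d\nu_i,d\nu_j)=d\bp_i^{T}\wedge d\bq_j+d\bp_j^T\wedge d\bq_i
\]
are globally defined on $U$. Differentiation gives
\[
\Theta_{ij}=dd^ch_{ij},\qquad h_{ij}=4\pi\,(\im\bu_i)^T(\im\tau)^{-1}\im\bu_j,
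\]
and $\Theta_{ii}=\ii\,\sigma^T\wedge(\im\tau)^{-1}\bar\sigma\ge0$ with $\sigma=d\bu_i-d\tau\,\bq_i$.

Consider a point of $Y$ where $D=\{t_1\cdots t_p=0\}$, and put $x_l=-\log|t_l|^2$. Let $v_e$ be the vanishing cycle of a node $e$, and let $n_{el}$ be the order in $t_l$ of its smoothing parameter. The logarithm of the total local monodromy has image $\operatorname{span}(v_e)$ and preserves $V$ and $V^\perp$. Therefore the projections of the $v_e$ to $V$ span an isotropic subspace $W$. We call $d=\dim W$ the \emph{toric rank} at the point.

Choose a $k$-rational symplectic basis such that $\alpha_1,\dots,\alpha_d$ span $W$. By the Riemann bilinear relations, the $\omega_s$ extend to a frame of $E$, and $(\im\tau)^{-1}$ is bounded near the point. The standard expansion of periods near a stable curve reads
\[
\tau=\sum_l\frac{\log t_l}{2\pi\ii}N_l+(\text{holomorphic}),\qquad
\bu_i=\sum_l\frac{\log t_l}{2\pi\ii}u_{il}+(\text{holomorphic}),
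\]
where
\[
N_l=\sum_en_{el}\,w_ew_e^T,\qquad u_{il}=\sum_en_{el}\,\epsilon_{ie}w_e.
\]
Here $w_e=(\int_{v_e}\omega_s)_s\in k^\rho$, and $\epsilon_{ie}$ is the intersection number of $\gamma_i$ and $v_e$. In particular, the logarithm of the Hodge norm of a nowhere vanishing local section of the Hodge bundle is $O(\log\sum x_l)$. Put $N(x)=\sum x_lN_l$ and $u_i(x)=\sum x_lu_{il}$.

\begin{lemma}\label{le:asym}
For $x\in\bR^p_{\ge0}$ the equation $N(x)y_i=u_i(x)$ has a solution that is bounded independently of $x$. The function $\varphi_{ij}(x)=y_i^TN(x)y_j$ is Lipschitz and homogeneous of degree one, and $h_{ij}=\varphi_{ij}(x)+O(1)$.
\end{lemma}

\begin{proof}
The equation is the normal equation of the system $w_e^Ty=\epsilon_{ie}$, with the nonnegative weights $\sum_ln_{el}x_l$. By Cramer's rule and the Cauchy--Binet formula, one solution is a convex combination of solutions of independent subsystems, which we may take from a fixed finite set. This gives a bound $C$. Now $\varphi_{ii}(x)=\max_{|y|\le C}(2y^Tu_i(x)-y^TN(x)y)$ is Lipschitz, and so is $\varphi_{ij}$ by polarization. Finally, $4\pi\im\tau=N(x)+O(1)$ and $\im\bu_i=(\im\tau)y_i+O(1)$. The estimate for $h_{ij}$ follows since $(\im\tau)^{-1}$ is bounded.
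\end{proof}

Let $\mathbf e_l$ be the standard basis of $\bR^p$. The functions $h_{ij}-\sum_l\varphi_{ij}(\mathbf e_l)x_l$ are local potentials of $\Theta_{ij}$ that are bounded near the smooth points of $D$. The difference of two of them therefore extends pluriharmonically across $D$. A partition of unity yields a smooth closed $(1,1)$-form $\theta_{ij}$ on $Y$ and a function $f_{ij}$ on $U$ with
\begin{equation}\label{eq:lear}
\Theta_{ij}=\theta_{ij}+dd^cf_{ij},\qquad f_{ij}=\varphi_{ij}(x)-\sum_l\varphi_{ij}(\mathbf e_l)x_l+O(1).
\end{equation}
The cohomology class of $\theta_{ij}$ is the \emph{height class}. It is characterized by the local boundedness of $f_{ij}$ near the smooth points of $D$.

\begin{lemma}\label{le:rational}
The class $\theta_{ij}$ lies in $H^2(Y,k)$.
\end{lemma}

\begin{proof}
It suffices to integrate over closed oriented surfaces $S\to Y$ that meet $D$ transversally at smooth points and are holomorphic near them. At such a point $p=1$, and we can take $y_i\in k^\rho$. Translating $\nu_i$ by a $k$-rational vector, we arrange that $u_{i1}=0$. Then the local monodromy acts linearly on $\nu_i$, the vector $\bq_i$ is bounded, and $N_1\bq_i=O(1/x_1)$. Hence the integrals of $d^cf_{ij}$ and of $B(\nu_i,d\nu_j)$ over small circles tend to zero.

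By Stokes' theorem, $\int_S\theta_{ij}=\int_{S\setminus D}B(d\nu_i,d\nu_j)$. For the same reason, the last integral does not change if we replace the $\nu_i$ by any other sections of the same flat affine bundles that vanish near the punctures in these coordinates. Choose sections that are affine on the faces of a triangulation and $k$-rational at its vertices. Then each face contributes an element of $k$.
\end{proof}

\section{The transverse volume form}\label{sec:beta}

Let $\cD_0$ be the space of pairs consisting of a complex structure on $V$ compatible with $B$ and a line $[\omega]$ of forms of type $(1,0)$. It is a $\bP^{\rho-1}$-bundle over the Siegel space, and $\cD_0=\Sp(V)/K$ with $K={\rm U}(1)\times{\rm U}(\rho-1)$. Let $\cD=\cD_0\times V^r$, with the complex structure for which the $\bu_i$ are holomorphic. The group $G=\Sp(V)\ltimes V^r$ acts holomorphically and transitively on $\cD$.

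The data $(\tau,[\omega],\nu_1,\dots,\nu_r)$ define local holomorphic maps $U\to\cD$ that are unique up to $G$. So every $G$-invariant form on $\cD$ defines a form on $U$, for which we use the same name. Examples are $\xi$, $\lambda_A$ and $\Theta_{ij}$.

Let $P\subset V$ be the symplectic plane orthogonal to the kernel of $\omega\colon V\to\bC$. Let $\pi_P$ be the projection to $P$ and $B_P(v,v')=B(\pi_Pv,\pi_Pv')$. The space of symplectic planes carries an invariant volume form $\beta_0$, of degree $2a-4$. Both $\xi\wedge\beta_0$ and $\xi^{a-1}$ are invariant volume forms on the homogeneous space of lines $[\omega]$ of positive area. We normalize $\beta_0$ so that they are equal, and define
\[
\beta=\beta_0\wedge w_P,\qquad w_P=\prod_{i=1}^r\tfrac12B_P(d\nu_i,d\nu_i).
\]

\begin{lemma}\label{le:beta}
The form $\frac{2(2\pi\ii)^a}{(a-1)!}\,\xi\wedge\beta$ equals \eqref{eq:measure}. For every $2$-form $\eta$ on $U$ we have $\eta\wedge\beta=(\eta/\xi)\,\xi\wedge\beta$.
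\end{lemma}

\begin{proof}
We have $b_i=\omega(\pi_P\nu_i)$, and $\omega\colon P\to\bC$ multiplies areas by $\Area(\omega)$. Modulo forms pulled back from the space of lines $[\omega]$, which are killed by $\xi^{a-1}$, we get $\frac12B_P(d\nu_i,d\nu_i)=\ii\,db_i\wedge d\bar b_i/(2\Area(\omega))$. This is the first claim.

The group ${\rm GL}_2^+(\bR)$ applies the same linear map to all periods, so $P$ and the $\pi_P\nu_i$ are constant on Teichm\"uller discs. Since $\beta_0$ has top degree in $P$, we may replace $\pi_Pd\nu_i$ by $d(\pi_P\nu_i)$ in $\beta$. Thus $\beta$ is annihilated by the tangent vectors of the discs, which gives the second claim.
\end{proof}

\begin{prop}\label{prop:beta}
There is a $G$-invariant form $\gamma$ on $\cD$ such that
\[
\beta=\frac{(a-1)!}{(a+r-1)!}\;\xi^{a-2}\wedge\det(\Theta_{ij})+d\gamma.
\]
\end{prop}

\begin{proof}
Let $\Lambda$ be the complexified exterior algebra of $(V^r)^*$, that is, the forms in the $d\nu_i$ with constant coefficients. The complex-valued $G$-invariant forms on $\cD$ are the $\Sp(V)$-equivariant $\Lambda$-valued forms on $\cD_0$. They form the relative Lie algebra complex $C^*(\mathfrak{sp}(V_\bC),K;\Lambda)$. This complex does not depend on the real form of the group. So it is also the complex of $\Sp(\rho)$-equivariant $\Lambda$-valued forms on $\Sp(\rho)/K$, where $\Sp(\rho)$ is the compact symplectic group. An exact equivariant form on this space has an equivariant primitive, by averaging. It therefore suffices to prove the identity in the de Rham cohomology of $\Sp(\rho)/K$ with coefficients in the vector space $\Lambda$.

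In the compact picture, $[\omega]$ varies in $\bC\bP^{a-1}$ and $P$ varies in the space $\mathbb{HP}^{\rho-1}$ of quaternionic lines of $V_\bC$. The form $\xi^{a-1}$ is a volume form on $\bC\bP^{a-1}$, so $[\xi]$ generates the cohomology ring. The relation $\xi\wedge\beta_0=\xi^{a-1}$ then gives $[\beta_0]=[\xi]^{a-2}$. The $\Lambda$-valued form $\beta_0\,w_P$ has top degree on $\mathbb{HP}^{\rho-1}$. It is thus cohomologous to $\beta_0\,\ol w$, where $\ol w\in\Lambda$ is the average of $w_P$ over $\mathbb{HP}^{\rho-1}$.

It remains to compute $\ol w$. Given a polynomial of bidegree $(r,r)$ in $(v,v')\in V_\bC^2$, polarize it to a multilinear form in $v_1,v_1',\dots,v_r,v_r'$, and substitute $d\nu_i$ for both $v_i$ and $v_i'$. This defines a linear map $\Pi$ with values in $\Lambda$. Expanding the permutations, respectively the binomial, gives
\[
\Pi(B^r)=\frac1{r!}\det(\Theta_{ij}),\qquad \Pi(B_P^r)=(r+1)\,w_P.
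\]
The average of $B_P(v,v')^r$ is an invariant polynomial of two vectors, so it equals $C\cdot B(v,v')^r$ for a constant $C$. Let $j$ be the quaternionic structure, normalized by $B(v,jv)=|v|^2$. Then $B_P(v,jv)=|\pi_Pv|^2$. As $\Sp(\rho)$ is transitive on the unit sphere of $\bC^a$, the constant $C$ is the mean of $(|v_1|^2+|v_2|^2)^r$ over this sphere, namely
\[
C=\frac{(r+1)!\,(a-1)!}{(a+r-1)!}.
\]
Hence $\ol w=\frac{C}{(r+1)!}\det(\Theta_{ij})$, as claimed.
\end{proof}

\section{Siegel--Veech constants as intersection numbers}\label{sec:int}

\subsection{Integration by parts}

Fix a K\"ahler form $\varpi_Y$ on $Y$. Let $\ell=-\log\|s_D\|^2\ge1$, where $s_D$ is the canonical section of $\cO(D)$ and the metric is smooth. Then $dd^c\ell$ extends smoothly to $Y$. We call a K\"ahler form $\varpi\geq\varpi_Y$ on $U$ \emph{tame} if $\varpi=\varpi'+dd^cu$, with $\varpi'$ smooth and closed on $Y$ and $u=O(\ell)$. We call a form on $U$ \emph{bounded} if it is bounded with respect to some tame form. Sums of tame forms are tame, so bounded forms make up an algebra. It contains the following forms.
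\begin{itemize}
\item The smooth forms on $Y$ and on its iterated blow-ups along boundary strata. Indeed, such a blow-up has a K\"ahler form that is tame.
\item The forms $\lambda_H$. They are semipositive and have potentials $O(\log\ell)$.
\item All $G$-invariant forms. For large $C$, the form $\xi+C\lambda_A+\sum\Theta_{ii}$ is an invariant K\"ahler form on $\cD$, and invariant forms have constant norm with respect to it. Its sum with $\varpi_Y$ is tame by \eqref{eq:lear}.
\end{itemize}

\begin{lemma}\label{le:stokes}
{\rm(i)} Bounded forms of top degree are integrable on $U$.

{\rm(ii)} If $\gamma$ has degree $2m-1$, and $\gamma$ and $d\gamma$ are bounded, then $\int_Ud\gamma=0$.

{\rm(iii)} For every closed bounded $(m-1,m-1)$-form $S$ there is a constant $C_S$ such that, for every function $v$ with $dd^cv$ bounded,
\[
\Bigl|\int_Udd^cv\wedge S\Bigr|\le C_S\limsup_{\ell\to\infty}\frac{|v|}{\ell}.
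\]
\end{lemma}

\begin{proof}
Let $T$ be a product of $m-1$ K\"ahler forms on $U$ with $M=\int_U\varpi_Y\wedge T<\infty$. Take a smooth convex function $F$ that vanishes on $[3,\infty)$ and has $F''\ge1$ on $[1,2]$. The function $tF(\ell/t)$ has compact support in $U$, so
\[
\frac1t\int F''(\ell/t)\,d\ell\wedge d^c\ell\wedge T=-\int F'(\ell/t)\,dd^c\ell\wedge T\le CM.
\]
Let $\sigma_t$ be the form $t^{-2}d\ell\wedge d^c\ell+t^{-1}\varpi_Y$ on $\{t\le\ell\le2t\}$, extended by zero. We obtain
\begin{equation}\label{eq:CLN}
\int\sigma_t\wedge T\le CM/t.
\end{equation}
Let $\chi_t=\chi(\ell/t)$, where $\chi$ decreases from $1$ to $0$ on $[1,2]$. Then $\pm dd^c\chi_t\le C\sigma_t$ and $d\chi_t\wedge d^c\chi_t\le C\sigma_t$.

If $\varpi=\varpi'+dd^cu$ is tame, then \eqref{eq:CLN} gives
\[
\int\chi_t\,\varpi\wedge T=\int\chi_t\,\varpi'\wedge T+\int u\,dd^c\chi_t\wedge T\le C'M.
\]
Applying this successively to $T=\varpi^j\wedge\varpi_Y^{m-1-j}$ shows that $\int\varpi^m<\infty$, which is (i). Now use \eqref{eq:CLN} with $T=\varpi^{m-1}$, where $\varpi$ bounds $\gamma$, respectively $S$. By Cauchy--Schwarz, $\int\chi_t\,d\gamma=-\int d\chi_t\wedge\gamma=O(t^{-1/2})$, which gives (ii). Finally,
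\[
\Bigl|\int\chi_t\,dd^cv\wedge S\Bigr|=\Bigl|\int v\,dd^c\chi_t\wedge S\Bigr|\le\frac Ct\sup_{t\le\ell\le2t}|v|,
\]
which gives (iii).
\end{proof}

The forms $\xi$ and $\lambda_H$ differ from smooth representatives of their classes on $Y$ by $dd^c$ of functions that are $O(\log\ell)$. By (iii), we may pass freely between the two inside the integrals below.

\subsection{Betti forms and height classes give the same integrals}

\begin{lemma}\label{le:vanish}
Let $Z$ be a smooth closed boundary stratum of a smooth model, with generic toric rank $d$. Then $\xi^{a-d}$ vanishes on $Z$.
\end{lemma}

\begin{proof}
The canonical extension $\ol A$ of $A$ has a logarithmic connection with nilpotent residues, so its rational Chern classes vanish \cite[Appendix~B]{EV86}. The sequence $0\to E\to\ol A\to E^*\to0$ gives Mumford's relation $c(E)c(E^*)=1$.

Pass to a finite cover of $Z$ on which the generic nodes and their branches are labeled. The residues at these nodes map $E$ onto a trivial bundle of rank $d$. Hence $c_i(E)=0$ for $i>e=\rho-d$. Since $\cO(-1)$ is a subbundle of $E$,
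\[
\xi^d\sum_{i\le e}c_i(E)\,\xi^{e-i}=c_\rho(E\otimes\cO(1))=0.
\]
Multiplying by $\sum_{i\le e}(-1)^ic_i(E)\xi^{e-i}$ and using Mumford's relation gives $\xi^{d+2e}=0$.
\end{proof}

\begin{prop}\label{prop:nocorr}
For every smooth closed $(1,1)$-form $\eta$ on $Y$,
\[
\int_U\xi^{a-2}\wedge\det(\Theta_{ij})\wedge\eta=\int_Y\xi^{a-2}\vartheta\,\eta.
\]
\end{prop}

\begin{proof}
Consider towers $Y\leftarrow Y_1\leftarrow\dots\leftarrow Y_r$ in which each arrow is a sequence of blow-ups along smooth connected boundary strata. Let $\Delta$ be the determinant whose $i$-th row consists of the height classes $\theta_{i1},\dots,\theta_{ir}$ of the model $Y_i$, pulled back to $Y_r$.

\emph{Step 1: the number $\int\xi^{a-2}\Delta\,\eta$ does not depend on the tower.} Let $\pi\colon Y'\to Y''$ be the last blow-up in the tower, with center $Z$ of codimension $p$ and exceptional divisor $F$. By \eqref{eq:lear}, applied on $Y''$ at a generic point of $Z$, the height classes of $Y'$ are
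\[
\pi^*\theta_{ij}+J_{ij}[F],\qquad J_{ij}=\varphi_{ij}(\mathbf e_1+\dots+\mathbf e_p)-\sum_l\varphi_{ij}(\mathbf e_l).
\]
Omitting this blow-up therefore changes $\Delta$ by a sum of terms, each of which is the product of $[F]^q$ with $q\ge1$, a $q\times q$ minor of $J$, and a class pulled back from $Y''$. Terms with $q<p$ do not contribute, since $\pi_*[F]^q=0$. Let $q\ge p$, and let $d$ be the generic toric rank on $Z$. If $d\ge2$, then $\xi^{a-2}$ vanishes on $Z$ by Lemma~\ref{le:vanish}. If $d=0$, then $J=0$.

If $d=1$, we can write $N_l=n_l\,ww^T$ and $u_{il}=n_l\,y_{il}\,w$, with a fixed vector $w$ and scalars $n_l\ge0$ and $y_{il}$. Put $\mathbf y_l=(y_{il})_i\in\bR^r$ and $\ol{\mathbf y}=\sum n_l\mathbf y_l/\sum n_l$. Then
\[
J=\Bigl(\sum_ln_l\Bigr)\ol{\mathbf y}\,\ol{\mathbf y}^T-\sum_ln_l\,\mathbf y_l\mathbf y_l^T=-\sum_{l=1}^pn_l(\mathbf y_l-\ol{\mathbf y})(\mathbf y_l-\ol{\mathbf y})^T.
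\]
The $p$ vectors $n_l(\mathbf y_l-\ol{\mathbf y})$ sum to zero. So $J$ has rank less than $p$, and its $q\times q$ minors vanish. By induction on the number of blow-ups, $\int\xi^{a-2}\Delta\,\eta=\int_Y\xi^{a-2}\vartheta\,\eta$.

\emph{Step 2: approximation.} We replace the rows of $\det(\Theta_{ij})$ one at a time. Suppose $Y_1,\dots,Y_{i-1}$ have been chosen and the first $i-1$ rows have been replaced by the smooth forms $\theta$ of these models. Expand along the $i$-th row. The integral becomes $\sum_j\int\Theta_{ij}\wedge S_j$, where the $S_j$ are closed and bounded and do not depend on $Y_i$.

A model $Y_i\to Y_{i-1}$ corresponds to a subdivision of the orthants $\bR^p_{\geq0}$ attached to $Y_{i-1}$. Up to $O(1)$, its function $f_{ij}$ in \eqref{eq:lear} is the difference between $\varphi_{ij}$ and the piecewise linear function that interpolates $\varphi_{ij}$ on the rays of the subdivision. Blow-ups of strata produce arbitrarily fine subdivisions \cite{DP85}, and $\varphi_{ij}$ is Lipschitz and homogeneous. So $\limsup|f_{ij}|/\ell$ can be made arbitrarily small. By Lemma~\ref{le:stokes}(iii), we can choose $Y_i$ so that replacing the $i$-th row changes the integral by less than a given $\varepsilon>0$.

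After $r$ steps, the left-hand side of the proposition is within $r\varepsilon$ of the number in Step~1.
\end{proof}

Combining Propositions~\ref{prop:beta} and~\ref{prop:nocorr} with Lemma~\ref{le:stokes}, we obtain
\begin{equation}\label{eq:key}
\int_U\eta\wedge\beta=\frac{(a-1)!}{(a+r-1)!}\int_Y\xi^{a-2}\vartheta\,\eta
\end{equation}
whenever $\eta$ is a smooth closed $(1,1)$-form on $Y$ or one of the curvature forms $\xi$, $\lambda_H$.

\subsection{Vertical divisors and the proof of the main theorem}

\begin{lemma}\label{le:vertical}
If $D'$ is a vertical divisor, then $\int_Y\xi^{a-2}\vartheta\,[D']=0$.
\end{lemma}

\begin{proof}
Let $f=-\log\|s_{D'}\|^2\geq 0$, so that $dd^cf$ is a smooth form on $Y$ representing $[D']$. Near a point of $D'$, some level parameter $t$ of the multi-scale compactification vanishes on $D'$. A component on the lowest level contains a zero, and by stability it contains an essential arc from this zero to a zero that stays away from the nodes. On nearby surfaces of area one, this arc has flat length $O(|t|)$. So the length $\operatorname{sys}$ of the shortest saddle connection satisfies $f\le C+2|\log\operatorname{sys}|$. The Siegel--Veech formula gives $\mathfrak m(\operatorname{sys}<\varepsilon)=O(\varepsilon^2)$ \cite{EM01}. Hence $f\in L^1(\mathfrak m)$.

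Up to a constant factor, the Laplacian $\triangle f$ along the Teichm\"uller discs is $dd^cf/\xi$. It lies in $L^1(\mathfrak m)$ by Lemmas~\ref{le:beta} and~\ref{le:stokes}(i). By Green's formula, the mean of $f$ on a hyperbolic circle of radius one, minus its value at the center, is the integral of $\triangle f$ against a fixed positive radial kernel. Integrate this identity over the center. By the ${\rm SL}_2(\bR)$-invariance of the measure, the left-hand side gives zero and the right-hand side gives a positive multiple of $\int\triangle f\,d\mathfrak m$. Thus $\int dd^cf\wedge\beta=0$, and \eqref{eq:key} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:field}]
Lemma~\ref{le:beta} and \eqref{eq:key} with $\eta=\xi$ give \eqref{eq:vol}. In particular $\int_Y\xi^{a-1}\vartheta\neq0$. For a flat sub-variation $H$, formula \eqref{eq:KF}, Lemma~\ref{le:beta} and \eqref{eq:key} give
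\begin{equation}\label{eq:LH}
L(H)=-\frac{\int_U\lambda_H\wedge\beta}{\int_U\xi\wedge\beta}=-\frac{\int_Y\xi^{a-2}\vartheta\,\lambda_H}{\int_Y\xi^{a-1}\vartheta}.
\end{equation}
For $H=H^1(X,\bR)$ this is the formula for $L(\cM)$. The formula for $\ca(\cM)$ follows from \eqref{eq:EKZ}, \eqref{eq:mumford} and Lemma~\ref{le:vertical}. The corollary follows from Lemma~\ref{le:rational}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Strata of quadratic differentials}

Let $\cQ$ be as in Theorem~\ref{thm:quad}. Let $\wh\cQ$ be the space of canonical double covers $(\wh X,\omega)$ with labeled preimages of the singularities. Here $V$ is the anti-invariant homology of $\wh X$, and we take $c_i=z_i^+-z_i^-$, where $z_i^\pm$ are the preimages of $z_i$.

The multi-scale compactification $Y$ of $\bP\wh\cQ$ is a smooth model (see \cite{CoMZ24} and \cite[Section~7]{CoMS}). Its boundary divisors are of two kinds. Either $X$ has a single horizontal node, or the level graph has two levels and no horizontal edges.

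\begin{prop}\label{prop:psi}
On $Y$ we have $\xi^{a-2}\vartheta=2^r\xi^{a-2}\psi_1\cdots\psi_r$.
\end{prop}

\begin{proof}
Since $c_i$ is anti-invariant, $\nu_i$ is its Abel--Jacobi image in the full Jacobian of $\wh X$. So $\theta_{ij}$ is the Lear extension of the inverse of the Deligne pairing $\langle c_i,c_j\rangle$. By \cite[Theorem~2.2]{HJ15}, along a disc transverse to a boundary divisor this extension is obtained by adding to $c_i$ and $c_j$ the vertical $\bQ$-divisors that make their degrees zero on all components of the special fiber. The marked sections are disjoint and $\wh X\to X$ is unramified at $z_i^\pm$. Hence $-\langle c_i,c_j\rangle$ equals $2\psi_i$ for $i=j$ and $0$ otherwise. We conclude that
\[
(\theta_{ij})=2\operatorname{diag}(\psi_1,\dots,\psi_r)-\sum_{D'}g(D')\,[D'],
\]
where $D'$ runs over the boundary divisors and the rational matrices $g(D')$ have the following property.
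\begin{itemize}
\item[$(*)$] If $\sum t_ic_i$ has degree zero on every component of the generic curve $\wh X$ over $D'$, then $g(D')\,t=0$.
\end{itemize}

If $D'$ is horizontal, the quadratic differential is not a square on any component of the normalization of $X$. Indeed, for a separating node the square root would have exactly one simple pole, and for a nonseparating node $\wh X$ would be disconnected. So $z_i^+$ and $z_i^-$ lie on the same component, and $g(D')=0$.

Expanding the determinant, we see that $\vartheta-2^r\psi_1\cdots\psi_r$ is a linear combination of classes
\begin{equation}\label{eq:term}
\det\bigl(g_{ij}(D_i)\bigr)_{i,j\in I}\cdot\prod_{i\in I}[D_i]\cdot\prod_{i\notin I}\psi_i,
\end{equation}
where $\emptyset\ne I\subset\{1,\dots,r\}$ and the $D_i$ are vertical. Let $Z$ be a component of $\bigcap D_i$. Its level graph has at least two levels and no horizontal edges. It suffices to show that either the determinant in \eqref{eq:term} is zero, or $\xi^{a-2}\prod_{i\notin I}\psi_i$ vanishes on a finite cover of $Z$.

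Let $\rho'$ be the rank of the anti-invariant Hodge bundle of the top level. This bundle contains $\cO(-1)$ and satisfies Mumford's relation. So $\xi^{2\rho'}=0$ on $Z$, as in Lemma~\ref{le:vanish}, and we are done unless $\rho'=\rho$. In that case neither the lower levels nor the dual graph of $\wh X$ carry any anti-invariant homology. In particular, the anti-invariant parts of the vanishing cycles are zero, and all residues vanish.

Let $X_v$ be a component of $X$ on the lowest level, with preimage $\wh X_v$. Let $T_v\subset\bR^r$ be the space of vectors $t$ such that $\sum t_ic_i$ is supported on $\wh X_v$ and has degree zero on each of its components. The differential on $\wh X_v$ has no residues and no absolute periods. By period coordinates, it is locally determined by its $\dim T_v$ relative periods. Hence the image of $Z$ in the moduli space of the pointed curve $X_v$ has dimension less than $\dim T_v$.

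If $X_v$ carries at least $\dim T_v$ of the points $z_i$ with $i\notin I$, then the product of their $\psi$-classes vanishes on $Z$. Otherwise $T_v$ contains a nonzero vector $t$ supported on $I$. The generic curve over each $D_i$ is a partial smoothing of the one over $Z$. So $(*)$ gives $g(D_i)\,t=0$ for all $i\in I$, and the determinant in \eqref{eq:term} is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
The map $\wh\cQ\to\cQ$ has degree $2^r$, the map $Y\to\bP\ol\cQ$ has degree $2^{r-1}$, and $\zeta$ pulls back to $2\xi$. A horizontal node of $X$ has two preimages, so the boundary class of $\wh X$ is twice that of $X$ modulo vertical divisors. Moreover $\ca(\wh\cQ)=2\ca(\cQ)$ by \cite[Lemma~1.1]{EKZ14}. The formula for $\ca(\cQ)$ now follows from Theorem~\ref{thm:main}, Lemma~\ref{le:vertical} and Proposition~\ref{prop:psi}. The formula for $L^+$ follows from \eqref{eq:LH} with $H=H^1(X,\bR)$.

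For the volume we use the convention of \cite{AEZ16}. The cover has area one, and the measure is the Lebesgue measure in the periods of a basis of the anti-invariant part of the relative integral homology of $\wh X$. This measure is $4^g$ times that of Section~\ref{sec:vol}. Indeed, if $s>0$, the Prym polarization has $g$ elementary divisors equal to $2$ and the others equal to $1$, and the boundary map is onto $\bigoplus\bZ c_i$. If $s=0$, there are $g-1$ elementary divisors, all equal to $2$, and the image of the boundary map consists of the combinations of the $c_i$ with even coefficient sum. Therefore
\[
\operatorname{vol}(\cQ)=\frac{4^g}{2^r}\cdot\frac{2(2\pi\ii)^a}{(a+r-1)!}\cdot2^r\int_Y\xi^{a-1}\Psi,
\qquad\int_Y\xi^{a-1}\Psi=2^{r-a}\int_{\bP\ol\cQ}\zeta^{a-1}\Psi.
\]
Since $2g+1-a=3-s$, this is the claimed formula.
\end{proof}

\subsection{Covers of the double pentagon}

Let $X_0\in\Omega\cM_{2,1}(2)$ be the surface glued from two regular pentagons. Its Weierstrass points are the zero $w_\infty$ and the midpoints $w_j$ of the five sides, indexed cyclically by $j\in\bZ/5$. By Veech \cite{Vee89}, $X_0$ generates a Teichm\"uller curve with a single cusp. Its affine group is generated by the hyperelliptic involution $\iota$, a rotation of order five, and the simple multitwist in the direction of side $0$.

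In that direction there are two cylinders of equal modulus.
\begin{itemize}
\item The short one has $w_2,w_3$ on its central curve. It occupies the fraction $s_+=(5-\sqrt5)/10$ of the area.
\item The long one has $w_1,w_4$ on its central curve. It occupies the fraction $s_-=(5+\sqrt5)/10$.
\end{itemize}
The rotation acts on the indices by $j\mapsto j+1$, and the multitwist by $j\mapsto-j$. So the pairs $\{i,j\}$ fall into two orbits of five: those of \emph{type $+$}, with $i-j=\pm1$, and those of \emph{type $-$}, with $i-j=\pm2$. On every surface $X$ in the orbit of $X_0$, we give a cylinder the type of the pair on its central curve. A cylinder of type $\pm$ has area fraction $s_\pm$. The Siegel--Veech constants of cylinders through a prescribed pair of Weierstrass points were studied by Pardo \cite{Par17}.

Take such an $X$, a pair $\{i,j\}$, and a point $x\in X$ that is not a Weierstrass point. Let $E_x\to X/\iota=\bP^1$ be the double cover branched over the images of $x,w_\infty,w_i,w_j$. Let $\widetilde X$ be the normalization of $X\times_{\bP^1}E_x$. Then $\widetilde X\to X$ is a double cover branched exactly at $x$ and $\iota x$. So $\widetilde X$ has genus four, and the pullback of $\omega$ has zeros of orders $(2,2,1,1)$.

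The surfaces $\widetilde X$ with $\{i,j\}$ of type $\pm$ form a connected ${\rm GL}_2^+(\bR)$-invariant family that is linear in period coordinates. It is closed in the stratum, since $\widetilde X$ acquires a short saddle connection when $X$ diverges or $x$ tends to a Weierstrass point. We let $\cM_\pm$ be this affine invariant submanifold, with the zeros labeled in any way. It has $a=2$, $r=1$ and $k=\bQ(\sqrt5)$. For its invariant probability measure, $X$ is distributed according to Haar measure, while $x$ and $\{i,j\}$ are uniform and independent given $X$.

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
Recall that $\ca\cdot\pi T^2$ is the mean, over surfaces of area one, of the sum of the area fractions of all cylinders of circumference at most $T$.

The Teichm\"uller curve has $L=4/3$ \cite{Bai07}, so its area Siegel--Veech constant is $10/(3\pi^2)$ by \eqref{eq:EKZ}. There is only one cusp, and each of its cylinders contributes in proportion to its area divided by the square of its circumference, that is, to its modulus. Hence each of the two types contributes $5/(3\pi^2)$.

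Fix $X$ and a cylinder $C$ of area fraction $s_C$, and choose $y\in C$ uniformly. The closed geodesic through $y$ projects to a simple loop in $X/\iota$. This loop bounds a disc containing the images of the two Weierstrass points of $C$ and of no others. The disc contains the image of $x$ exactly when $x$ lies in $C$ and is closer to the central curve than $y$. This happens with probability $s_C/2$. The geodesic lifts to two closed geodesics of the same length if the disc contains an even number of branch points of $E_x$. Otherwise it lifts to one of twice the length.

Let $e_C$ be the probability that $\{i,j\}$ meets the pair of $C$ in an even number of points. The first case then has probability
\[
p_C=e_C\Bigl(1-\frac{s_C}2\Bigr)+(1-e_C)\frac{s_C}2.
\]
Listing the five pairs shows that $e_C=3/5$ if $C$ has the same type as $\{i,j\}$, and $e_C=1/5$ otherwise. So for $\cM_\pm$ the two types of cylinders give
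\[
p=\frac35-\frac{s_\pm}{10},\qquad p'=\frac15+\frac{3s_\mp}{10},\qquad p+p'=\frac9{10}\pm\frac{\sqrt5}{25}.
\]
Doubling a circumference divides the contribution by $4$. Rescaling $\widetilde X$ from area two to area one multiplies the total by $2$. Therefore
\[
\pi^2\ca(\cM_\pm)=2\cdot\frac53\Bigl(p+\frac{1-p}4+p'+\frac{1-p'}4\Bigr)=\frac{47}{12}\pm\frac{\sqrt5}{10}.
\]
Since $\kappa_\mu=25/3$, formula \eqref{eq:EKZ} gives $L(\cM_\pm)=2\pm\sqrt5/30$. Finally, whenever the right-hand side of \eqref{eq:conj} is defined, it lies in $\pi^{-2}\bQ$. The same holds with any rational class in place of $\psi_1\cdots\psi_r$.
\end{proof}

\end{document}
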